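# A smooth Cartan–Kähler theorem for relative algebroids with nonsingular characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fernandes and Smilde showed that a formally integrable relative algebroid has realizations if it is real analytic. We prove that C^∞ data suffice whenever the complex characteristic variety is nonsingular, in the sense of Definition 1. The variety may have any dimension and codimension, and both real and non-real points. No ellipticity or hyperbolicity is assumed. The same result follows for nonlinear overdetermined systems of PDEs. The examples of Lewy and Mizohata show that the hypothesis cannot be dropped.

## 1. Introduction

### Known results

We use the terminology of Fernandes and Smilde [3]. A relative algebroid of rank $n$ over a foliated manifold $(M,\mathcal F)$ is locally a system of structure equations
$$D\theta^i=-\tfrac12c^i_{jk}(x,y)\,\theta^j\wedge\theta^k,\qquad Dx^\mu=F^\mu_i(x,y)\,\theta^i .$$
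A *realization* is an $n$-manifold with a coframe and functions satisfying these equations with $D=d$. The algebroid is a *relative Lie algebroid* if it is formally integrable, that is, if all prolongations $M^{(k+1)}\to M^{(k)}$ exist and are surjective submersions.

The three main theorems of [3] are the following.

1. A 1-integrable relative algebroid whose Spencer groups $H^{k,2}$, $k\ge0$, vanish is formally integrable. This extends Goldschmidt [5].
2. An **analytic** relative Lie algebroid has a realization through every point of every $M^{(k)}$. This rests on work of Cartan, Kähler and Bryant [2].
3. A PDE has an associated relative algebroid with the same solutions and prolongations.

For smooth relative algebroids, existence is known in finite type (see [4]). Smilde [17] expects it for Cartan character $s_1=1$.

For smooth PDEs, existence is known in several special classes:

- class one (Lie; see Kruglikov [12]);
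- one unknown in two variables with distinct real characteristics (Kakié [11]);
- involutive hyperbolic systems (Yang [19]);
- determined systems that are elliptic, or of real principal type (Goodman–Yang [6]);
- the Cauchy–Riemann equations [15] and related linear first-order systems [9];
- linear elliptic systems satisfying the δ-estimate (see [18]).

To my knowledge, local solvability of general smooth overdetermined elliptic systems, which is Spencer's problem [18], remains open even in the linear case.

### The new result

Let $\sigma(m,\zeta)$ be a matrix of real homogeneous polynomials in $\zeta$, of a common degree, depending smoothly on $m$. For $\zeta\in\mathbb C^n\setminus0$ put
$$K(m,\zeta)=\ker\sigma(m,\zeta),\qquad \Sigma=\{(m,\zeta):K(m,\zeta)\ne0\}.$$
Write $\Sigma_m$ for the fibre of $\Sigma$ over $m$.

**Definition 1.** The symbol $\sigma$ is *nonsingular at $m_0$* if the following hold for each $\zeta_0\in\Sigma_{m_0}$.

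- **(N1)** Near $(m_0,\zeta_0)$ we have $\Sigma=\{\ell_1=\dots=\ell_c=0\}$ with $c\geq0$. The $\ell_j$ are smooth, holomorphic in $\zeta$, and have independent $\zeta$-differentials.
- **(N2)** $\dim K$ is constant on $\Sigma$ near $(m_0,\zeta_0)$.
- **(N3)** For some basis $\eta_1,\dots,\eta_c$ of a complement of $T_{\zeta_0}\Sigma_{m_0}$, the following holds at $(m_0,\zeta_0)$: if $w_j\in K$ and $\sum_j(\partial_{\eta_j}\sigma)w_j\in\operatorname{im}\sigma$, then all $w_j=0$.

The symbol is *simple at $m_0$* if $\Sigma_{m_0}$ is a complex submanifold on which $\dim K=1$ and (N3) holds. This condition involves only the point $m_0$.

For a relative algebroid on a bundle $B$, let $\mathfrak g_0=\mathcal F$. Let $\mathfrak g_k\subset B^*\otimes\mathfrak g_{k-1}$ be the prolongations of its tableau, denoted $\tau^{(k)}$ in [3]. The *symbol* of the algebroid is
$$\sigma(m,\zeta)w=[\zeta\otimes w]\in(B^*\otimes\mathcal F)/\mathfrak g_1,\qquad w\in\mathcal F .$$

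**Theorem A.** *Suppose the symbol of a $C^\infty$ relative Lie algebroid is nonsingular at $m_0$, or simple at $m_0$. Then for every $k$ and every point of $M^{(k)}$ over $m_0$ there is a $C^\infty$ realization through that point.*

In particular, for such symbols the hypotheses of the first theorem of [3] yield actual smooth realizations.

**Corollary 1.** *Let $\mathcal R$ be a smooth, formally integrable, possibly nonlinear and overdetermined system of PDEs. Suppose its principal symbol is nonsingular or simple at $m_0\in\mathcal R$. Then every finite jet of a formal solution over $m_0$ is the jet of a smooth local solution.*

For one unknown function, it suffices that the principal symbols at $m_0$ define a smooth projective scheme. Corollary 1 solves Spencer's local solvability problem for nonsingular symbols, and extends it to nonlinear and non-elliptic systems. The Newlander–Nirenberg theorem corresponds to two disjoint projective subspaces.

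**Corollary 2.** *Suppose a smooth relative Lie algebroid has $\dim\mathfrak g_k=s$ for all large $k$, and $\Sigma_{m_0}$ contains $s$ distinct complex lines. Then the conclusion of Theorem A holds. For $s=1$ the condition on $\Sigma_{m_0}$ is automatic.*

The case $s=1$ gives the existence statement expected in [17].

**The hypothesis is needed.** Regard Lewy's equation [13] and Mizohata's equation $(\partial_1+ix_1\partial_2)u=f$ [14] as real systems. Both are formally integrable, and both are unsolvable near $0$ for suitable smooth $f$.

- For Lewy's equation, the projective characteristic variety is a pair of lines meeting at one point.
- For Mizohata's equation, each fibre taken alone satisfies Definition 1, but two points of multiplicity one merge at $x_1=0$. So the pointwise criterion fails if $\dim K=2$ is allowed.

Theorem A does not contain the results of [6, 19], which allow some singular varieties.

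**Method.** Microlocally, the linearized equation and its compatibility operator form an approximate Koszul complex. We prove a Carleman estimate for it and run a Newton iteration on shrinking balls. The borrowed ideas are:

- microlocal normal forms of complexes (see [16]) and integrability of characteristics [7];
- the Bochner–Kodaira identity and Hörmander's weighted estimates [9, 10];
- Agmon's decay argument [1];
- the Nash–Moser method for nonlinear complexes, as in Hamilton [8].

## 2. Symbols

Let $V=\mathbb R^n$. Vector spaces are complexified when necessary.

**Lemma 1.** *Let $\mathfrak g\subset S^kV^*\otimes W$ and its prolongation $\mathfrak g'\subset V^*\otimes\mathfrak g$ be smooth families of constant rank. Put $\sigma(\zeta)w=\zeta^kw \bmod\mathfrak g$ and $\sigma'(\zeta)h=\zeta\otimes h\bmod\mathfrak g'$. Then $\sigma$ and $\sigma'$ have the same $\Sigma$, and one is nonsingular (or simple) if and only if the other is.*

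*Proof.* The space $\mathfrak g'$ consists of the symmetric tensors in $V^*\otimes\mathfrak g$. Hence $K'=\zeta^kK$, and only (N3) needs checking. The tensor $\sum\eta_j\otimes\zeta^kw_j+\zeta\otimes h$ is symmetric exactly when
$$h=k\sum\eta_j\zeta^{k-1}w_j+\zeta^kw_0\tag{1}$$
for some $w_0$. This $h$ lies in $\mathfrak g$ exactly when $\sum(\partial_{\eta_j}\sigma)w_j+\sigma w_0=0$. ∎

Let $p(u,\zeta)$ be a symbol that is linear in $\zeta$. We say that $p$ has *Koszul form at $u_0$* if, for each $\zeta_0\neq0$, there is a conic neighbourhood of $(u_0,\zeta_0)$, called a *patch*, on which
$$p=U\tilde pU',\qquad \tilde p(y,y',y'')=(\ell_1y,\dots,\ell_cy,\ \zeta_ny',\ 0).\tag{2}$$
Here the coordinates may be renumbered, $y,y',y''$ are vectors, and $y$ is absent if $c=0$. We require:

- $\zeta_n\neq0$, $c<n$, and $\ell_j=\zeta_j-\varphi_j(u,\zeta_{c+1},\dots,\zeta_n)$ vanishes at $(u_0,\zeta_0)$;
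- all functions are smooth and holomorphic in $\zeta$;
- $U,U'$ are invertible and homogeneous of degree 0, and the $\ell_j$ are homogeneous of degree 1;
- if $\zeta_0$ is real, then the $\ell_j$ are real for real $\zeta$.

We write vectors in the target of $\tilde p$ as $v=(v_1,\dots,v_c,v_I,v_J)$.

**Lemma 2.** *A linear symbol that is nonsingular at $u_0$ has Koszul form at $u_0$.*

*Proof.* Where the rank is locally constant, Gaussian elimination gives (2) with $c=0$.

Otherwise, (N1) and the implicit function theorem express $\Sigma$ as a graph $\zeta_j=\varphi_j$, $j\le c$. Since $\Sigma$ is conic and invariant under conjugation, the $\varphi_j$ have the required homogeneity and reality.

Elimination turns $p$ into $\operatorname{diag}(p',\zeta_nI)$, where $p'$ has $\dim K$ columns. By (N2), $p'$ vanishes on $\Sigma$, so $p'=\sum\ell_jp_j$. Condition (N3) says that the block matrix $(p_1,\dots,p_c)$ is injective at the base point. Completing it to an invertible matrix gives (2). ∎

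## 3. Reduction to a quasilinear system

Let $E_0,E_1,E_2$ be Euclidean spaces. For maps $u$ from open subsets of $\mathbb R^n$ to a neighbourhood of $u_0\in E_0$, consider
$$F(u)=\sum A_j(u)\partial_ju+f(u),\qquad Q_uh=\sum B_j(u)\partial_jh+\big(G(u)\partial u+G_0(u)\big)h .$$
The coefficients are real and smooth. The functions $F(u)$ and $h$ take values in $E_1$, and $Q_uh$ takes values in $E_2$. Put $p=\sum A_j\zeta_j$ and $q=\sum B_j\zeta_j$.

**Theorem B.** *Assume:*

- **(H0)** *$Q_uF(u)=0$ for every $u$.*
- **(H1)** *Every polynomial $h$ with $q(u_0,\partial)h=0$ equals $p(u_0,\partial)v$ for some polynomial $v$.*
- **(H2)** *$p$ has Koszul form at $u_0$.*

*Then $F(u)=0$ has a smooth solution near $0$ with $u(0)=u_0$.*

Let $P_u$ be the linearization of $F$ at $u$. Differentiating (H0) gives
$$Q_uP_u=R_u,\tag{3}$$
where $R_u$ is a first-order operator. Its coefficients are linear in $(F(u),\partial F(u))$, and its leading coefficients are linear in $F(u)$, with factors that are smooth in $(u,\partial u)$. In particular, $qp=0$.

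By graded duality, (H1) says that the rows of $q(u_0,\cdot)$ generate all polynomial rows annihilating $p(u_0,\cdot)$. The ring of convergent power series at $\zeta_0$ is flat over $\mathbb C[\zeta]$. Hence (H1) implies:

- **(H1′)** Every germ at $\zeta_0$ of a holomorphic row annihilating $p(u_0,\cdot)$ is a holomorphic combination of the rows of $q(u_0,\cdot)$.

### Proof of Theorem A from Theorem B

The prolongation maps are surjective, so we may take $k$ large. By the δ-Poincaré lemma [18], we may then assume that
$$V^*\otimes\mathfrak g_{j+1}\xrightarrow{\delta}\wedge^2V^*\otimes\mathfrak g_j\xrightarrow{\delta}\wedge^3V^*\otimes\mathfrak g_{j-1}\tag{4}$$
is exact at $m_0$ for all $j>k$.

Choose a flat frame of $B$, and coordinates $a\in W$ on $M^{(k)}$ near the given point. By [3, §3], $M^{(k+1)}\to M^{(k)}$ is an affine bundle modelled on $\mathfrak g_{k+1}$. In affine fibre coordinates $z$, the prolonged structure equations are
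$$D\theta=C(a),\qquad Da=b(a,z)=b_0(a)+\sum z^\nu b_\nu(a).$$
The $b_\nu(a)$ form a basis of $\mathfrak g_{k+1}\subset V^*\otimes\mathfrak g_k\subset V^*\otimes W$.

Our unknown is $u=(\theta,a)$, where $\theta$ is now a coframe on an open subset of $\mathbb R^n$. Let $u_0$ consist of the identity matrix and the given point. Using $\theta$, regard $C$, $b_0$ and $b_\nu$ as forms on $\mathbb R^n$. Let $\mathfrak g_u$ be the span of the $b_\nu$.

Let $\Pi_u$ be the projection of $V^*\otimes W$ along $\mathfrak g_u$ onto a fixed complement. Let $\Pi'_u$ be the projection of $\wedge^2V^*\otimes W$ along $V^*\wedge\mathfrak g_u$ onto a fixed complement. The space $V^*\wedge\mathfrak g_u$ has constant dimension $n\dim\mathfrak g_{k+1}-\dim\mathfrak g_{k+2}$, so both projections are smooth near $u_0$. Set
$$F(u)=(\Upsilon,\Psi)=\big(d\theta-C,\ \Pi_u(da-b_0)\big).$$
Then $da=b(a,z)+\Psi$ for a unique $z$, which is affine in $\partial u$. A solution of $F(u)=0$ is a realization of the prolongation, and therefore gives a realization of the original algebroid. It remains to check (H0)–(H2).

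**(H0).** Differentiate $d\theta=C+\Upsilon$ and $da=b+\Psi$, and substitute these same equations. Over each $(a,z)$ choose a point of $M^{(k+2)}$. It prescribes values $Dz^\nu$ for which $DC=0$ and $Db=0$. We obtain
$$d\Upsilon+\mathcal L_1(\Upsilon,\Psi)=0,\qquad d\Psi+\mathcal L_2(\Upsilon,\Psi)=-\sum(dz^\nu-Dz^\nu)\wedge b_\nu .$$
The $\mathcal L_i$ are linear maps, smooth in $u$ and affine in $z$. Applying $\Pi'_u$ to the second identity removes its right side. This defines $Q_u$ and proves (H0). The symbols are
$$p(\dot\theta,\dot a)=\big(\zeta\wedge\dot\theta,\ \Pi_u(\zeta\otimes\dot a)\big),\qquad q(\Upsilon,\Psi)=\big(\zeta\wedge\Upsilon,\ \Pi'_u(\zeta\wedge\Psi)\big).$$

**(H1).** For the first summand this is the polynomial Poincaré lemma. For the second, put $\mathfrak h_0=W$ and $\mathfrak h_j=\mathfrak g_{k+j}$ for $j\ge1$, taken at $m_0$. Choose signs so that $d\delta=-\delta d$. We claim, for all $j\ge0$:

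> If $\gamma$ and $\gamma'$ are polynomial 1-forms with values in $\mathfrak h_j$ and $\mathfrak h_{j+1}$, and $d\gamma=\delta\gamma'$, then $\gamma=d\alpha+\delta\beta$ for polynomials $\alpha,\beta$ with values in $\mathfrak h_j,\mathfrak h_{j+1}$.

Use induction on $\deg\gamma$. The claim is clear if $d\gamma=0$. Otherwise we may choose $\gamma'$ with $\deg\gamma'<\deg\gamma$. Since $\delta d\gamma'=0$, exactness of (4) gives $d\gamma'=\delta\gamma''$. By induction, $\gamma'=d\alpha'+\delta\beta'$. Then $\gamma+\delta\alpha'$ is closed, which proves the claim. The case $j=0$ gives (H1).

**(H2).** The first summand of $p$ has constant rank for $\zeta\neq0$. The second is nonsingular or simple by Lemma 1, because enlarging $\mathfrak g_k$ to $W$ changes neither $K$ nor (N3). By Lemma 2, it suffices to show that simple implies nonsingular for this summand.

Apply Lemma 2 with $u$ frozen at $u_0$, and then eliminate the invertible block for nearby $u$. This gives the form $\operatorname{diag}(\phi,\zeta_nI)$, where $\phi$ is a single column. The entries $\phi_1,\dots,\phi_c$ have independent $\zeta$-differentials, and $\phi_i(u_0,\cdot)\equiv0$ for $i>c$.

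By (H1′), for $i>c$ the $i$-th coordinate row equals $Z_i(\zeta)q(u_0,\zeta)$ in these frames. The identity $Z_i(\zeta)q(u,\zeta)p(u,\zeta)=0$ gives
$$\sum_j(\delta_{ij}+o(1))\phi_j=0\qquad(i>c,\ u\to u_0).$$
So all the $\phi_i$ are combinations of $\phi_1,\dots,\phi_c$. This proves (N1) and (N2). ∎

### Proofs of the corollaries

Corollary 1 follows from Theorem A, Lemma 1, and the third theorem of [3], applied to the first prolongation of $\mathcal R$.

For Corollary 2, view $\mathfrak g_k$ as a subspace of $S^kV^*\otimes\mathcal F$. The $s$ lines give elements $\zeta_i^kw_i\in\mathfrak g_k$. A further line, or a second kernel vector, would give one more such element. A failure of (N3) would give an element of the form (1) with some $w_j\ne0$, $j\ge1$.

For finitely many distinct lines, the spaces $\zeta_i^{k-1}V^*$ are independent when $k$ is large. So in each case $\dim\mathfrak g_k\ge s+1$, a contradiction. Hence the symbol is simple.

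If $s=1$, then $\mathfrak g_{k+1}\subset V^*\otimes\mathfrak g_k$ is spanned by a decomposable tensor, so $\Sigma_{m_0}\neq\emptyset$ by Lemma 1. ∎

The rest of the paper proves Theorem B.

## 4. The compatibility operator on a patch

Replace $f$ and $G_0$ by $\rho f$ and $\rho G_0$, where $0<\rho\le1$. This is the effect of dilating $x$, so it preserves the hypotheses, and it suffices to solve the equation for one value of $\rho$. All constants below are independent of $\rho$.

**Lemma 3.** *After shrinking the patches, the following hold.*

*(a) There is a matrix $Z$, smooth, holomorphic in $\zeta$ and of degree 0, with*
$$ZqU=\tilde q,\qquad \tilde qv=\big((\ell_iv_j-\ell_jv_i)_{i<j},\ \zeta_nv_J\big).$$

*(b) For any map $u(x)$, the functions $\ell_j(u(x),\zeta)$ satisfy*
$$\{\ell_i,\ell_j\}:=\partial_\zeta\ell_i\cdot\partial_x\ell_j-\partial_x\ell_i\cdot\partial_\zeta\ell_j=\sum_ke_{ij}^k\ell_k+r_{ij}F(u).$$
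*Here $e^k_{ij}$ and $r_{ij}$ are smooth in $(u,\partial u,\zeta)$ and $\rho\in[0,1]$, and are homogeneous in $\zeta$ of degrees 0 and 1.*

*Proof.* (a) Write $qUv=\sum q_jv_j+q_Iv_I+q_Jv_J$. Since $qp=0$, we have $q_I=0$ and $\sum q_j\ell_j=0$. In the coordinates $(\ell,\zeta_{c+1},\dots,\zeta_n)$, the Poincaré homotopy formula gives
$$q_j=\sum_i\ell_i\int_0^1t\,(\partial_{\ell_i}q_j-\partial_{\ell_j}q_i)(t\ell)\,dt .$$
Thus $qU=Y\tilde q$ with $Y$ of degree 0.

By (H1′), at $u=u_0$ we have $\tilde q=Z_0(\zeta)qU$ for some holomorphic $Z_0$. So $(I-Z_0Y)\tilde q=0$ there. A holomorphic row annihilating $\tilde q$ vanishes at $\zeta_0$, because $\zeta_n\ne0$ and the $d\ell_j$ are independent. Hence $Z_0Y=I$ at the base point. Take $Z=(Z_0(\zeta_0)Y)^{-1}Z_0(\zeta_0)$.

(b) Let $p_0,q_0$ be the zeroth-order coefficients of $P_u,Q_u$, and let $r_1$ be the first-order symbol of $R_u$. By (3),
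$$\partial_\zeta q\cdot\partial_xp+qp_0+q_0p=r_1.$$
By (2) and (a), there are a row $\alpha$ of $Z$ and a column $\beta$ of $U'^{-1}$ with
$$\alpha q=\ell_i\epsilon_j-\ell_j\epsilon_i,\qquad p\beta=\sum\ell_ke_k.$$
Here the $\epsilon_j$ are rows of $U^{-1}$, the $e_k$ are columns of $U$, and $\epsilon_je_k=\delta_{jk}$. On $\{\ell=0\}$ we therefore have
$$\{\ell_i,\ell_j\}=\partial_\zeta(\alpha q)\cdot\partial_x(p\beta)=\alpha(\partial_\zeta q\cdot\partial_xp)\beta=\alpha r_1\beta .$$
The middle equality uses $qp=0$, its first derivatives, and $\alpha q=0=p\beta$. Since $r_1$ is linear in $F(u)$, Hadamard's lemma finishes the proof. ∎

## 5. Carleman estimates

Unmarked norms are $L^2$ norms, and $B_r$ is the ball of radius $r$ about $0$. Given $\mu>0$, call a smooth map $u$ *admissible* on a ball if, on that ball,
$$\|u-u_0\|_{C^{k_0}}\le c_0,\qquad\|F(u)\|_{C^{k_0}}\le\mu .$$
The constants $k_0\ge5$ and $c_0>0$ are fixed below. For a real weight $\Phi$, put
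$$P=e^{-\Phi}P_ue^\Phi,\qquad Q=e^{-\Phi}Q_ue^\Phi,\qquad\mathcal Dw=(P^*w,\ Qw,\ \mu\nabla w).$$

**Lemma 4.** *There are $k_0,c_0,N$ with the following property. Let $u$ be admissible on $B_2$. Let $\Lambda\ge2$, $T\ge\Lambda^N$ and $\mu T\le1$. Suppose that on $B_2$*
$$|\partial^\alpha\Phi|\le\Lambda T\ \ (1\le|\alpha|\le k_0),\qquad\Phi''\ge T/\Lambda,\qquad c_0\Phi''\ge|\partial u||\nabla\Phi|.\tag{5}$$
*Then for $w\in C_0^\infty(B_1)$,*
$$\sqrt T\|w\|\le\Lambda^N\big(\|\mathcal Dw\|+T^{3/2}\|w\|_{H^{-1}}\big).$$
*The last term can be omitted if $|\nabla\Phi|\ge T/\Lambda$ on $B_2$.*

*Proof.* We use the Weyl calculus for the metric $|dx|^2+|d\xi|^2/(T^2+|\xi|^2)$. Its composition and $L^2$-boundedness theorems [10, Theorems 18.5.4 and 18.6.3] hold uniformly in $T\ge1$, and each estimate involves finitely many seminorms.

In this proof, $S^k$ denotes symbols of order $k$ whose relevant seminorms are bounded by fixed powers of $\Lambda$. The notations $\lesssim$ and $O(\cdot)$ also allow a fixed power of $\Lambda$. We choose $k_0$ so that the finitely many seminorms used involve at most $k_0$ derivatives of $u$, $F(u)$ and $\Phi$.

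*Step 1: localization.* Put $\zeta=\xi-i\nabla\Phi(x)$. Up to bounded operators, $P=i\,p(u,\zeta)^w$ and $Q=i\,q(u,\zeta)^w$. Where $|\zeta|\gtrsim T$, a smooth function of $(u,\partial u,\zeta)$ that is homogeneous of degree $k$ in $\zeta$ satisfies the $S^k$ estimates.

Cover the unit sphere of $\mathbb C^n$ by finitely many patches, taking $c_0$ small. A partition of unity gives
$$w=\sum_\chi\chi^ww+\chi_{\rm low}^ww .$$
Each $\chi\in S^0$ is supported in a patch, in $\{|\zeta|\ge T/(2\Lambda)\}$, and over $B_{3/2}$. The symbol $\chi_{\rm low}$ is supported in $\{|\zeta|\le T/\Lambda\}$. Hence $\|\chi^w_{\rm low}w\|\lesssim T\|w\|_{H^{-1}}$, and $\chi_{\rm low}=0$ if $|\nabla\Phi|\ge T/\Lambda$.

Fix $\chi$, and put $w_0=\chi^ww$ and $\mathcal E=\|\mathcal Dw\|+\|w\|$. It suffices to prove
$$\sqrt T\|w_0\|\lesssim\mathcal E,\tag{6}$$
because the term $\|w\|$ can then be absorbed by taking $N$ large.

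Symbols defined on the patch are multiplied by a cutoff equal to 1 near $\operatorname{supp}\chi$. By the composition theorem, identities valid on the patch may be used in operators applied to $w_0$, with errors $O(\|w\|)$.

*Step 2: normalizing the commutators.* Let $l_j(x,\xi)=\ell_j(u(x),\xi-i\nabla\Phi)$. Then
$$\tfrac1i\{l_j,\bar l_k\}=2\Phi''(\partial_\zeta\ell_j,\overline{\partial_\zeta\ell_k})+b_{jk},\qquad b_{jk}=\tfrac1i\big(\partial_\zeta\ell_j\cdot\overline{\partial_x\ell_k}-\partial_x\ell_j\cdot\overline{\partial_\zeta\ell_k}\big),$$
where $\partial_x$ in $b_{jk}$ acts only through $u$.

If the centre $\zeta_0$ of the patch is not real, take the patch so small that $|\zeta|\le C|\operatorname{Im}\zeta|$, and set $b'=b$. If $\zeta_0$ is real, let $b'$ be the Hermitian part of the matrix $b_{jk}-\frac1i\{\ell_j,\ell_k\}$. This vanishes for real $\zeta$.

In both cases $b'$ is a combination of the components of $\operatorname{Im}\zeta=-\nabla\Phi$, with smooth coefficients of degree 0 that are linear in $\partial u$. So $|b'|\le C|\partial u||\nabla\Phi|$, with $C$ independent of $\Lambda$. By (5), for small $c_0$ the matrix
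$$\mathcal C_{jk}=2\Phi''(\partial_\zeta\ell_j,\overline{\partial_\zeta\ell_k})+b'_{jk}$$
satisfies $\mathcal C\ge T/\Lambda$ and $\mathcal C/T\in S^0$.

Replace the vector $l$ by $(\mathcal C/T)^{-1/2}l$. Make the corresponding linear changes in $U$ and $Z$, so that (2) and Lemma 3(a) still hold. By Lemma 3(b) and the Leibniz rule,
$$\tfrac1i\{l_j,\bar l_k\}\in T\delta_{jk}+\sum_i(S^0l_i+S^0\bar l_i)+\mu S^1.\tag{7}$$

Put $L_j=l_j^w$ and $X^2=\sum\|L_jw_0\|^2+T\|w_0\|^2$. Let $y=a^ww_0$ with $a\in S^0$. Then $\|L_jy\|+\sqrt T\|y\|\lesssim X$ and $\|y\|\lesssim\mathcal E$. By (7) and $\mu T\le1$,
$$\|([L_j,L_k^*]-T\delta_{jk})y\|\lesssim X+\sum_i\|L_i^*y\|+\mathcal E .$$
Combining this with $\|L_j^*y\|^2=\|L_jy\|^2+\langle[L_j,L_j^*]y,y\rangle$ gives
$$\|L_j^*y\|+\|([L_j,L_k^*]-T\delta_{jk})y\|\lesssim X+\mathcal E.\tag{8}$$

*Step 3: a polarized Bochner–Kodaira identity.* Since $U$ need not be unitary, we use two vectors:
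$$v=(U^{-1})^ww_0,\qquad v'=(U^*)^ww_0 .$$
The identities $\tilde qU^{-1}=Zq$ and $\tilde p^*U^*=(U'^*)^{-1}p^*$, and the ellipticity of $\zeta_n$ on the patch, give
$$\|L_iv_j-L_jv_i\|+\Big\|\sum_jL_j^*v'_j\Big\|+\|a^wv_J\|+\|a^wv'_I\|\lesssim\mathcal E\qquad(a\in S^1).\tag{9}$$
Consider
$$\mathcal I=\sum_i\langle L_iv,L_iv'\rangle+T\langle v,v'\rangle .$$
Commuting $(U^{-1})^w$ and $(U^*)^w$ past the $L_i$ gives $\mathcal I=X^2+O(\mathcal EX+\mathcal E^2)$.

Now estimate $\mathcal I$ component by component. By (9) with $a=l_i$ and $a=T$, the $I$ and $J$ components contribute $O(\mathcal EX)$. The remaining components contribute exactly
$$\sum_{i,j}\langle L_iv_j-L_jv_i,L_iv'_j\rangle+\Big\langle\sum_iL_i^*v_i,\sum_jL_j^*v_j'\Big\rangle-\sum_{i,j}\big\langle([L_j,L_i^*]-T\delta_{ij})v_i,v_j'\big\rangle .$$
By (8) and (9), this is $O(\mathcal EX+\mathcal E^2)$. Hence $X\lesssim\mathcal E$, which proves (6). ∎

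We shall apply Lemma 4 to small balls by rescaling them to unit size. This preserves admissibility, with a smaller $\rho$, and multiplies $\mathcal D$ by the radius. The last condition in (5) is scale invariant. It holds whenever $\Phi''\ge|\nabla\Phi|$ before rescaling, which is true for both weights below.

We also use the following inequality. If $\sum\psi_i^2=1$ on $\operatorname{supp}w$, then
$$\sum\|\mathcal D(\psi_iw)\|^2\le2\|\mathcal Dw\|^2+C\int\sum|\nabla\psi_i|^2|w|^2 .\tag{10}$$

The next lemma handles the critical point of the weight.

**Lemma 5.** *After decreasing $c_0$, there is a constant $C$ with the following property. If $\Phi=\tau|x|^2/2$, $\tau\ge C$, $\mu\tau\le1$, and $u$ is admissible on $B_{1/2}$, then*
$$\sqrt\tau\|w\|\le C\|\mathcal Dw\|\qquad(w\in C_0^\infty(B_{1/4})).$$

*Proof.* Let $R$ be large and put $d_0=R/\sqrt\tau$. Cover $B_{1/4}$, with bounded overlap, by $B_{d_0}$ and by balls $B(x_i,d_i)$ with $d_i=|x_i|/4$ and $d_0/2\le|x_i|\le1/4$. Take a subordinate partition as in (10), with $\sum|\nabla\psi_i|^2\le C\tau/R^2$ and $\psi_0(x)=\psi(\sqrt\tau x)$ for a fixed $\psi$.

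Lemma 4 applies on each rescaled ball, with $T=\tau d_i^2$ and $\Lambda=6$. The $H^{-1}$ term occurs only on the central ball. Put $\tilde w(y)=\tau^{-n/4}w(y/\sqrt\tau)$. Summing gives
$$\|w\|^2\le C\tau^{-1}\|\mathcal Dw\|^2+CR^{-2}\|w\|^2+C_R\|\psi\tilde w\|_{H^{-1}}^2,$$
with $C$ independent of $R$. Fix $R$ so that the middle term can be absorbed.

Suppose the lemma fails for every $c_0$. Then there is a sequence with $u\to u_0$ in $C^{k_0}$, $\tau\to\infty$, $\|w\|=1$ and $\tau^{-1/2}\|\mathcal Dw\|\to0$. By the last inequality and Rellich's theorem, a subsequence of $\tilde w$ converges weakly in $L^2$ to some $w_\infty\ne0$. This limit satisfies
$$p(u_0,\partial+y)^*w_\infty=0,\qquad q(u_0,\partial+y)w_\infty=0 .$$

The operators $\partial_j+y_j$ lower the Hermite degree by one, and their adjoints raise it by one. So each Hermite component $e^{-|y|^2/2}h$ of $w_\infty$ satisfies both equations.

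The second equation says that $q(u_0,\partial)h=0$. By (H1), the component equals $p(u_0,\partial+y)(e^{-|y|^2/2}v)$ for a polynomial $v$. By the first equation it is then orthogonal to itself. Thus $w_\infty=0$, a contradiction. ∎

We now add a steep wall to the weight. Put $\gamma=1/(10N+10)$. For small $\varepsilon>0$ and $r\in[3/4,1]$, define
$$\tau=\sqrt{\log(1/\varepsilon)},\qquad\lambda=\tau^\gamma,\qquad\mu=\sqrt\varepsilon,$$
$$t(x)=5+\sqrt\lambda\,(|x|^2-r^2),\qquad\Phi=\tau\big(|x|^2/2+e^{\sqrt\lambda\,t}\big).$$
Then $B_r=\{t<5\}$. With $H=\tau(1+2\lambda e^{\sqrt\lambda t})$, we have on $B_r$
$$\nabla\Phi=Hx,\qquad\Phi''\ge H,\qquad|\partial^\alpha\Phi|\le C_\alpha\lambda^{|\alpha|-1}H=\varepsilon^{-o(1)}\quad(|\alpha|\ge1).$$

**Lemma 6.** *If $\varepsilon$ is small and $u$ is admissible on $B_r$, then $\|H^{1/4}w\|\le\|\mathcal Dw\|$ for all $w\in C_0^\infty(\{t<4\})$.*

*Proof.* On $B_{1/4}$ we have $|\nabla\Phi-\tau x|\le1$ and $H\le2\tau$. So Lemma 5 gives $\|H^{1/2}w\|\le C\|\mathcal Dw\|$ for $w$ supported there.

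Cover $\{|x|\ge1/8,\ t\le4\}$ by balls of radius $1/\lambda$ centred in that set. Their doubles lie in $B_r$. On each double, $H$ is comparable to its value $H_0$ at the centre. Lemma 4 applies after rescaling, with $T=H_0/\lambda$ and $\Lambda=\lambda^2$, and without the $H^{-1}$ term.

By (10),
$$\|H^{1/2}w\|\le C\lambda^{2N}(\|\mathcal Dw\|+\lambda\|w\|).$$
Since $\lambda^{2N+1}\le\tau^{1/5}$ and $H\ge\tau$, the lemma follows. ∎

## 6. The iteration

Put $a=8n+40$. We may assume that the coefficients of $F$ are defined on the closed $2c_0$-ball about $u_0$.

**Lemma 7.** *There is an integer $s_0$, and for each integer $s\ge s_0$ a number $\bar\varepsilon(s)>0$, with the following property. Suppose $\varepsilon\le\bar\varepsilon(s)$, $r\in[3/4,1]$, and $u\in C^\infty(\bar B_r)$ satisfies*
$$\|u-u_0\|_{C^{k_0}}\le c_0,\qquad\|F(u)\|_{C^0}\le\varepsilon,\qquad\|u\|_{C^s}\le\varepsilon^{-a}.$$
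*Then there is a smooth $u^+$ on $\bar B_{r_+}$, where $r_+^2=r^2-6/\sqrt\lambda$, such that*
$$\|u^+-u\|_{C^{k_0}}\le\varepsilon^{1/2},\qquad\|F(u^+)\|_{C^0}\le\varepsilon^{5/4},\qquad\|u^+\|_{C^{s+1}}\le\varepsilon^{-5a/4}.$$
*For fixed parameters, the map $u\mapsto u^+$ is continuous in the $C^\infty$ topology.*

*Proof.* In this proof, $\lesssim$ allows constants depending on $s$. Put $\vartheta=\varepsilon^{-(a+2)/s}$. Any quantity of size $\varepsilon^{-o(1)}$ is at most $\vartheta$ when $\varepsilon$ is small.

We use the interpolation inequalities for $C^j$ norms and the standard composition estimate $\|\phi(u,\partial u)\|_{C^j}\lesssim1+\|u\|_{C^{j+1}}$. For $s\ge a+2$ they give
$$\|u\|_{C^j}\lesssim\vartheta^{j-2}\ \ (2\le j\le s),\qquad\|F(u)\|_{C^j}\lesssim\varepsilon\vartheta^j\ \ (j\le s-1).\tag{11}$$
In particular, $u$ is admissible with $\mu=\sqrt\varepsilon$ if $s_0$ is large and $\varepsilon$ is small.

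*Step 1: an elliptic problem on $\mathbb R^n$.* Choose fixed smooth functions of $t$, with values in $[0,1]$, as follows.

| Function | Equals 1 for | Equals 0 for |
|---|---|---|
| $\kappa$ | $t\le1$ | $t\ge2$ |
| $\omega$ | $t\ge3$ | $t\le2$ |
| $\eta$ | $t\ge3.5$ | $t\le3$ |
| $\chi_1$ | $t\le3.5$ | $t\ge3.9$ |
| $\chi$ | $t\le4$ | $t\ge4.5$ |

Their gradients in $x$ are $O(\sqrt\lambda)$. Put $\hat P=\chi P$, $\hat Q=\chi Q$, and
$$\hat Dw=(\hat P^*w,\ \hat Qw,\ \mu\nabla w,\ \tau^4\eta w).$$

Apply Lemma 6 to $\chi_1w$. The last component of $\hat Dw$ controls both the commutator with $\chi_1$ and the function $(1-\chi_1)w$. Since $H\ge\tau$ everywhere and $H^{1/4}\ge\tau^4$ for $t\ge1$, we get
$$\tau^{1/4}\|w\|\le3\|\hat Dw\|,\qquad\tau^4\|w\|_{L^2(t\ge1)}\le3\|\hat Dw\|\qquad(w\in H^1(\mathbb R^n)).\tag{12}$$

By the Lax–Milgram theorem there is a unique $w\in H^1$ with
$$\hat D^*\hat Dw=g:=e^{-\Phi}\kappa F(u).$$
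It is real. The operator is uniformly elliptic and has constant coefficients outside a compact set, so $w\in H^\infty$.

*Step 2: derivative bounds.* Let $m\in\{s-2,s-1\}$ be even, and put $J=(1-\vartheta^{-2}\Delta)^{m/2}$. Let $1\le|\alpha|\le m$. By (11), the $\alpha$-th derivatives of the leading coefficients of $\hat D$ and $\hat D^*$ are $O(\sqrt\lambda\,\vartheta^{|\alpha|-1})$. Those of the zeroth-order coefficients are $O(\vartheta^{|\alpha|})$.

By the Leibniz rule, $[J,\hat D]J^{-1}$ and $[J,\hat D^*]J^{-1}$ therefore have $L^2$ operator norm $O(\sqrt\lambda)=o(\tau^{1/4})$. By (12),
$$\langle Jg,Jw\rangle\ge\tfrac12\|\hat DJw\|^2\ge\|Jw\|^2 .$$
Since $\Phi\ge0$, (11) gives $\|Jg\|\lesssim\varepsilon$. Hence
$$\|w\|_{H^j}\lesssim\varepsilon\vartheta^j\qquad(j\le s-2).\tag{13}$$

*Step 3: decay in the wall.* The gradient of $\tau^2\omega$ is $o(\tau^4)$ and is supported in $\{t\ge2\}$. By the second inequality in (12),
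$$\langle g,e^{2\tau^2\omega}w\rangle\ge\tfrac12\|\hat D(e^{\tau^2\omega}w)\|^2\ge\|e^{\tau^2\omega}w\|^2 .$$
Since $\omega=0$ on $\operatorname{supp}g$ and $e^{-\tau^2}=\varepsilon$, this gives
$$\|w\|_{L^2(t\ge3)}\le\varepsilon\|g\|\lesssim\varepsilon^2.\tag{14}$$

*Step 4: the linear error.* Write $g=\hat P\hat P^*w+y+e$, where
$$y=\hat Q^*\hat Qw,\qquad e=-\mu^2\Delta w+\tau^8\eta^2w .$$
By (13) and (14), $\|e\|\lesssim\varepsilon^2\vartheta^2$. Pairing with $y$ gives
$$\|y\|^2=\langle\hat Qg,\hat Qw\rangle-\langle\hat Q^*\hat Q\hat P\hat P^*w,w\rangle-\langle e,y\rangle .$$

By (H0), $\hat Qg=e^{-\Phi}q(u,\nabla\kappa)F(u)$. This is supported in $\{t\ge1\}$, where $e^{-\Phi}\le\varepsilon$. So the first term is $O(\varepsilon^3\vartheta^2)$.

Split the second term into two regions.

- On $\{t<4\}$, (3) shows that the operator equals $Q^*e^{-\Phi}R_ue^\Phi P^*$. This has order three and coefficients $O(\varepsilon\vartheta^3)$. By (13), the contribution is $O(\varepsilon^3\vartheta^6)$.
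- On $\{t\ge4\}$, the operator has order at most four and coefficients $O(\vartheta)$. By (13) and (14), the contribution is $O(\varepsilon^3\vartheta^5)$.

Therefore $\|y\|\lesssim\varepsilon^{3/2}\vartheta^3$.

*Step 5: correction and smoothing.* On the ball $\Omega=\{t\le0\}$ we have $e^\Phi\le e^{2\tau}\le\vartheta$. There, put $v=-e^\Phi\hat P^*w$. Then $F(u)+P_uv=e^\Phi(y+e)$. By Step 4, (13) and Sobolev's inequality,
$$\|F(u)+P_uv\|_{L^2(\Omega)}\lesssim\varepsilon^{3/2}\vartheta^4,\qquad\|v\|_{C^j(\Omega)}\lesssim\varepsilon\vartheta^{j+n+2}\quad(j\le s-n-3).$$
The Taylor remainder of $F$ is $O(\|v\|_{C^1}^2)$. So for $s_0$ large, on $\Omega$,
$$\|F(u+v)\|_{L^2}\lesssim\varepsilon^{1.4},\qquad\|u+v\|_{C^{s-n-3}}+\|F(u+v)\|_{C^{s-n-4}}\lesssim\varepsilon^{-a-1}.$$
After increasing $s_0$, interpolation gives $\|F(u+v)\|_{C^0}\lesssim\varepsilon^{1.3}$.

Let $u^+$ be the mollification of $u+v$ at scale $\varepsilon^2$, restricted to $\{t\le-1\}=\bar B_{r_+}$. Since $u+v$ is bounded in $C^2$, mollification changes $F$ by $O(\varepsilon^2)$. Moreover,
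$$\|u^+-u\|_{C^{k_0}}\lesssim\varepsilon\vartheta^{k_0+n+2},\qquad\|u^+\|_{C^{s+1}}\lesssim\varepsilon^{-2(n+4)-a-1}=\varepsilon\cdot\varepsilon^{-5a/4}.$$
The three stated bounds follow for $s_0$ large and $\varepsilon$ small.

Finally, the Lax–Milgram solution $w\in H^1$ depends continuously on $u$. Hence $v\in L^2(\Omega)$ does too, and so does $u^+\in C^\infty$. ∎

### Proof of Theorem B

Let $\varepsilon_j=\varepsilon_0^{(5/4)^j}$, with $\varepsilon_0\le\bar\varepsilon(s_0)$. Starting from $s_0$, put $s_{j+1}=s_j+1$ if $\varepsilon_{j+1}\le\bar\varepsilon(s_j+1)$, and $s_{j+1}=s_j$ otherwise. Then $\varepsilon_j\le\bar\varepsilon(s_j)$ and $s_j\to\infty$.

The numbers $\lambda_j^{-1/2}=(\log(1/\varepsilon_j))^{-\gamma/4}$ decrease geometrically. So we can choose $\varepsilon_0$ small enough that
$$\sum6\lambda_j^{-1/2}\le\tfrac7{16},\qquad\sum\varepsilon_j^{1/2}\le\tfrac{c_0}2,\qquad|u_0|+c_0\le\varepsilon_0^{-a}.$$

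Let $\mathcal B$ be the closed ball of radius $c_0/2$ about $u_0$. Choose $\rho$ with $\rho|f|\le\varepsilon_0$ on $\mathcal B$. For each $z\in\mathcal B$, the constant map $u^{(0)}\equiv z$ on $\bar B_1$ satisfies the hypotheses of Lemma 7.

Apply the lemma repeatedly, with parameters $(\varepsilon_j,s_j)$. By the choice of $\varepsilon_0$, the radii stay at least $3/4$ and the hypotheses persist. On $\bar B_{3/4}$ the iterates satisfy
$$\|u^{(j+1)}-u^{(j)}\|_{C^0}\le\varepsilon_j^{1/2},\qquad\|u^{(j+1)}-u^{(j)}\|_{C^{s_j}}\le2\varepsilon_j^{-5a/4}.$$

Fix $k$. Since $s_j\to\infty$, we can interpolate with a fixed sufficiently high norm. This gives $\|u^{(j+1)}-u^{(j)}\|_{C^k}\le C_k\varepsilon_j^{1/4}$ for large $j$. So the iterates converge in $C^\infty$ to a solution $u_z$ of $F(u)=0$, and $|u_z(0)-z|\le c_0/2$.

The convergence is uniform in $z$, so $u_z(0)$ is continuous in $z$. The map $z\mapsto u_0+z-u_z(0)$ sends $\mathcal B$ to itself. By Brouwer's theorem it has a fixed point $z$, and then $u_z(0)=u_0$. Undoing the dilation by $\rho$ proves Theorem B, and with it Theorem A. ∎
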